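\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\CO}{\mathcal{CO}}
\newcommand{\Db}{\mathrm{D}^b}
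\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\Real}{Re}

\title{Free quotients of symplectic Torelli groups of $K3$ surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the symplectic Torelli group of a K\"ahler $K3$ surface retracts onto a free group of infinite rank whenever infinitely many homology classes contain Lagrangian spheres. This covers every integral K\"ahler form, as well as forms which have no algebraic mirror. When there are only finitely many such classes, the Torelli group acts on Fukaya-isomorphism classes of spheres through a finitely generated group. The proof combines the mirror theorem of Hacking and Keating with semistable reduction in a noncommutative deformation of the mirror.
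\end{abstract}

\maketitle

\section{Introduction}

The square of a Dehn twist in a symplectic four-manifold is smoothly isotopic to the identity. A $K3$ surface may contain Lagrangian spheres in infinitely many homology classes, and one would like to know how independent the resulting symplectic mapping classes are. This paper shows that, for every K\"ahler form with that property, squared twists generate a free group of infinite rank which splits off the symplectic Torelli group.

\subsection{Context and questions}

As in \cite{SS}, a \emph{symplectic $K3$} is a symplectic manifold $(X,\omega)$ isomorphic to a complex $K3$ surface with a K\"ahler form. We consider the groups
\begin{align*}
G(X,\omega)&=\pi_0\Symp(X,\omega),\\
I(X,\omega)&=\ker\,[G(X,\omega)\to\Aut H^*(X;\Z)] &&\text{(symplectic Torelli group)},\\
K(X,\omega)&=\ker\,[G(X,\omega)\to\pi_0\Diff(X)] &&\text{(smoothly trivial classes)}.
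\end{align*}
We identify $H_2(X)$ with $H^2(X)$ and put
\[
N=[\omega]^\perp\cap H^2(X;\Z),\qquad \Delta(X,\omega)=\{\delta\in N:\delta^2=-2\}.
\]
The elements of $\Delta(X,\omega)$ are exactly the classes of oriented Lagrangian spheres.

Sheridan and Smith \cite[Theorem 1.1]{SS} proved that $I(X,\omega)$ surjects onto a free group of infinite rank for sufficiently irrational ambient K\"ahler forms on the mirror quartic and the mirror double plane. In these examples $N$ has rank three and the mirror has Picard rank one, so that its autoequivalences are known by a theorem of Bayer and Bridgeland \cite{BB}. This leaves the following question.

\begin{enumerate}
\item[(Q1)] For which K\"ahler classes does $I(X,\omega)$ have a free quotient of infinite rank?
\end{enumerate}

Using Seiberg--Witten theory, Smirnov \cite{Smirnov} showed that $K(X,\omega)$ is infinitely generated whenever $\Delta(X,\omega)$ is infinite. Mu\~noz-Ech\'aniz \cite{ME} showed, with no K\"ahler hypothesis, that squared twists in homologically distinct spheres span a free abelian summand of the abelianization of $K(X,\omega)$. Both arguments produce abelian quotients.

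Non-abelian splitting results are expected to follow from mirror symmetry and Bridgeland's conjecture on stability conditions; see \cite[Remark 1.2]{SS} and \cite[Section 8.2]{KSW}. Hacking and Keating \cite{HK} have proved mirror symmetry for all integral K\"ahler forms, and Fan, Lee and Li \cite{FLL} have announced the contractibility of Bridgeland's distinguished component. That route needs a projective mirror, whose Mukai lattice should be $N$ and has rank at least three. However, the classes for which $\Delta(X,\omega)$ is infinite sweep out a countable union of subspaces of codimension two (Lemma \ref{lem:exist}), and at a very general point of any of these subspaces $N$ has rank two.

\subsection{Results}

\begin{thm}\label{thm:main}
Let $(X,\omega)$ be any symplectic $K3$ for which $\Delta(X,\omega)$ is infinite. Then there are homomorphisms
\[
F_\infty\longrightarrow K(X,\omega)\subset I(X,\omega)\longrightarrow F_\infty
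\]
whose composition is the identity, where $F_\infty$ is the free group of countably infinite rank. The image of the first map is generated by squared Dehn twists.
\end{thm}

In particular, every countable group is a quotient of both $I(X,\omega)$ and $K(X,\omega)$. If $[\omega]$ is rational then $N$ contains $U\oplus E_8$, so the hypothesis holds.

\begin{cor}
The symplectic Torelli group of every polarized $K3$ surface, for instance of a quartic with the Fubini--Study form, surjects onto $F_\infty$.
\end{cor}

\begin{rmk}
The fundamental group of the space of symplectic forms isotopic to $\omega$ surjects onto $K(X,\omega)$ \cite[Remark 1.3]{SS}. It therefore also surjects onto $F_\infty$ whenever $\Delta(X,\omega)$ is infinite.
\end{rmk}

The hypothesis of Theorem \ref{thm:main} is sharp for the part of the Torelli group that Lagrangian spheres can detect. Call two spheres \emph{Fukaya-isomorphic} if, suitably graded, they are isomorphic in the Fukaya category. Let $\bar I(X,\omega)$ be the image of $I(X,\omega)$ in the permutation group of the set of Fukaya-isomorphism classes of spheres.

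\begin{thm}\label{thm:sharp}
Let $(X,\omega)$ be a symplectic $K3$.
\begin{enumerate}
\item If $\Delta(X,\omega)$ is infinite, then $\bar I(X,\omega)$ surjects onto $F_\infty$. If moreover $N$ has rank two, then $\bar I(X,\omega)\cong F_\infty$.
\item If $\Delta(X,\omega)$ is finite, then $\bar I(X,\omega)$ is finitely generated.
\end{enumerate}
\end{thm}

Both theorems rest on a classification of spheres, of which the following is a special case.

\begin{thm}\label{thm:spheres}
Suppose that $N$ has rank two or that $\Delta(X,\omega)$ is finite. Then there are Lagrangian spheres $L_1,\dots,L_r$, with linearly independent classes, such that every Lagrangian sphere is Fukaya-isomorphic to the image of some $L_i$ under a word in the Dehn twists $\tau_{L_1}^{\pm1},\dots,\tau_{L_r}^{\pm1}$.
\end{thm}

\subsection{Outline}

We choose a subgroup $M\subset N$ of rank two containing infinitely many $(-2)$-classes, and consider only spheres whose class lies in $M$. Holomorphic polygons bounded by such spheres can be weighted by their classes in $H_2(X)/M$. The purpose of these ``generic coefficients'' is to make all the $(-2)$-classes outside $M$ disappear. The argument then has four steps.

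\begin{itemize}
\item Fukaya's trick \cite{Fukaya} moves any finite collection of spheres to a nearby rational K\"ahler class, without changing its Floer theory with generic coefficients.
\item At the rational class there is a mirror $Y$ by \cite{HK}, and generic coefficients give a formal deformation of $\Db(Y)$. A variant of Langton's semistable reduction \cite{Langton} yields a bounded t-structure with finite length heart on the generic fibre.
\item This heart has exactly two simple spherical objects. A tilting argument shows that every pair of spheres with the same Floer cohomology is obtained from them by twisting.
\item It follows that the Torelli group acts on our spheres through the group generated by two Dehn twists, and that group is free.
\end{itemize}

We use only the existence of stability conditions on $Y$ \cite{Br08}. No case of Bridgeland's conjecture is needed.

Several of these ideas have precedents. That squared twists become trivial under deformation is due to Seidel \cite{SeidelLect}. Huybrechts, Macr\`i and Stellari \cite{HMS09} studied autoequivalences of a $K3$ surface through the generic fibre of a formal deformation with few spherical objects. Semistable reduction for stability conditions in algebraic families is developed in \cite{BLMNPS}. The tilting argument is close to that of Hara and Wemyss \cite{HW} in Dynkin type; see also \cite{IU} for affine type $A$. The freeness argument is essentially Keating's \cite{Keating}.

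\subsection{Further questions}

We prove nothing about the kernel of $I(X,\omega)\to\bar I(X,\omega)$. So the converse of Theorem \ref{thm:main} is established only for $\bar I(X,\omega)$.

\begin{enumerate}
\item[(Q2)] Is $I(X,\omega)$ finitely generated when $\Delta(X,\omega)$ is finite?
\end{enumerate}

Also, our retraction sees the $(-2)$-classes of one rank two subgroup at a time. It does not settle the following.

\begin{enumerate}
\item[(Q3)] Is the monodromy map, from the fundamental group of the moduli space of marked $K3$ surfaces with K\"ahler class $[\omega]$ to $I(X,\omega)$, always split injective?
\end{enumerate}

\section{Preliminaries}

\subsection{Lattices}

A \emph{root} is an integral class of square $-2$. We write $\Delta(M)$ for the set of roots in a subgroup $M\subset H^2(X;\Z)$. The form on $M$ is allowed to be degenerate.

\begin{defn}
A subgroup $M\subset N$ is \emph{admissible} if it is primitive, contains a root, and is either negative definite or of rank two.
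\end{defn}

\begin{lem}\label{lem:exist}
If $\Delta(N)$ is infinite, there is an admissible $M$ of rank two with $\Delta(M)$ infinite. If $\Delta(N)$ is finite and non-empty, then $N$ is admissible.
\end{lem}

\begin{proof}
Let $\Delta(N)$ be infinite, and suppose that any two non-proportional roots have product $0$ or $\pm1$. Choose finitely many roots with the same span as $\Delta(N)$. Two distinct roots $\delta,\delta'$ must have the same products with all of them. Then $\delta\cdot\delta'=-2$, a contradiction. So there are non-proportional roots with $|\delta\cdot\delta'|\ge2$. Reflecting them in each other gives infinitely many roots, and we take for $M$ the saturation of their span.

Now let $\Delta(N)$ be finite, with $\delta\in\Delta(N)$. The form on $N$ is non-degenerate, since $\delta+f$ is a root for each $f$ in its radical. A finite index subgroup of $O(N)$ fixes $\delta$. By Borel's density theorem this is impossible if $N$ is indefinite of rank at least three.
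\end{proof}

\begin{lem}\label{lem:linear}
Let $M$ be admissible.
\begin{enumerate}
\item Inside any real quadratic space of signature $(2,t)$, the orthogonal complement of $M_\R$ contains a positive vector.
\item Any roots of $M$ which lie in an open half-space and have pairwise non-negative products are linearly independent.
\end{enumerate}
\end{lem}

\begin{proof}
(1) is clear if $M$ is negative definite. Otherwise $M_\R=\R\delta+\R w$ for a root $\delta$, and a positive two-plane in $\delta^\perp$ meets $w^\perp$ non-trivially.

For (2), write a minimal linear relation as $v=\sum a_i\delta_i=\sum b_j\delta_j$, with positive coefficients and disjoint index sets. The half-space condition shows that $v\neq0$, and pairing the two expressions gives $v^2\ge0$. This is impossible if $M$ is negative definite. If $M$ has rank two, the relation has at most three terms. Then $v$ is a multiple of a root, which is again impossible.
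\end{proof}

\subsection{Basic configurations of spheres}

\begin{lem}\label{lem:basic}
Let $M$ be admissible. There are graded Lagrangian spheres $L_1,\dots,L_r$, pairwise transverse and with all intersection points of degree one, whose classes $\delta_1,\dots,\delta_r$ form a basis of the span of $\Delta(M)$. If $\Delta(M)$ is infinite, then $r=2$ and $\delta_1\cdot\delta_2\geq2$.
\end{lem}

We call $(L_1,\dots,L_r)$ a \emph{basic configuration} for $M$.

\begin{proof}
Put $\kappa=[\omega]$, so that $\kappa^\perp$ has signature $(2,19)$. By Lemma \ref{lem:linear} we may choose a very general $y\in\kappa^\perp\cap M^\perp$ with $y^2=\kappa^2$. Then $y^\perp\cap N=M$. Choose $x$ orthogonal to $\kappa$ and $y$, with $x^2=\kappa^2$, and orthogonal to no root of $M$.

There is a marked $K3$ surface with holomorphic form $\Omega$ of class $x+iy$ and K\"ahler class $\kappa$. The moduli space of marked $K3$ surfaces with this K\"ahler class has two components, distinguished by the orientation of the period plane \cite[Section 3.2]{SS}. After changing the sign of $x$ if necessary, Yau's and Moser's theorems identify $(X,\omega)$ with this surface and its Ricci-flat K\"ahler form, compatibly with the markings.

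Rotate the hyperk\"ahler structure so that the holomorphic form becomes $\Imag\Omega+i\omega$ and the K\"ahler class becomes $x$. The new Picard group is $M$. Let $C_i$ be the smooth rational curves for the new complex structure, and $\delta_i$ their classes. Every root of $M$ lies in the orbit of some $\delta_i$ under the group generated by the reflections in the $\delta_j$ \cite[Chapter 8]{Huy}. The $\delta_i$ are independent by Lemma \ref{lem:linear}. If $\Delta(M)$ is infinite then $M$ has rank two and the reflection group is infinite, so $r=2$ and $\delta_1\cdot\delta_2\ge2$.

The $C_i$ are special Lagrangian of phase zero for $(\omega,\Omega)$, and we grade them accordingly. Near each intersection point choose holomorphic Darboux coordinates for $\Imag\Omega+i\omega$. Translations in these coordinates are Hamiltonian for $\omega$. Move each curve by a small generic translation, cut off in a region where the curves are disjoint. The resulting spheres $L_i$ are transverse, and are still special Lagrangian of phase zero near their intersections. At an intersection point the two characteristic angles lie in $(0,\pi)$ and add up to $\pi$ times the degree. So the degree is one.
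\end{proof}

\section{Fukaya categories and mirror symmetry}

\subsection{The mirror theorem}

Let $\Lambda$ be the Novikov field over $\C$, with variable $q$. We use the strictly unobstructed Fukaya category of \cite{SeidelQuartic,SeidelFlux}, as in \cite[Section 5.1]{SS}, and write $\cF$ for its full subcategory of graded spheres.

It is convenient to allow tame almost complex structures. This gives no new isomorphism classes, because the isomorphism class of a sphere $L$ does not depend on its auxiliary structure $J_L$. Indeed, a small perfect Morse function gives Floer complexes between $(L,J_L)$ and $(L,J_L')$ with one generator in each of the degrees $0$ and $2$. The product of the degree zero generators has non-zero leading term, coming from constant maps.

For a spherical object $S$, let $T_S$ be the twist functor, defined by the triangles $\Hom^*(S,E)\otimes S\to E\to T_SE$. It is an autoequivalence \cite{ST}. We use the following standard facts.

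\begin{enumerate}
\item[(F1)] Graded spheres are spherical objects, Hamiltonian isotopic spheres are isomorphic, and $\chi(L,L')=-[L]\cdot[L']$. Moreover $\tau_LL'\cong T_LL'$. See \cite{SeidelBook,SeidelQuartic,Oh} and \cite[Section 7.2]{SS}.
\item[(F2)] There is a closed--open map $\CO:H^2(X;\C)\to HH^2(\cF)$, and a trace $\phi:HH_2(\cF)\to\Lambda$ obtained by integrating the open--closed map \cite[Section 5.6]{SS}. Since $L$ bounds no non-constant discs, the component $\CO(\beta)_L\in HF^2(L,L)=H^2(L;\Lambda)$ is $\beta|_L$. Its trace is $\beta\cdot[L]$, up to a universal sign which we suppress.
\end{enumerate}

\begin{thm}[Hacking--Keating \cite{HK}]\label{thm:HK}
Suppose that $[\omega]$ is rational. There is a projective $K3$ surface $Y$ over $\Lambda$, with $\Pic Y\cong U\oplus E_8^{\oplus2}\oplus\langle-2d\rangle$ for some $d>0$, and a quasi-equivalence between the split-closed derived Fukaya category of $(X,\omega)$ and $\Db(Y)$. Every line bundle on $Y$ corresponds to a graded Lagrangian sphere.
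\end{thm}

See \cite[Sections 1.2--1.4]{HK}; the spheres are the sections of an almost toric fibration. We have rescaled $\omega$ to be primitive and integral, and extended scalars from $\C((q))$ to $\Lambda$. As line bundles split-generate $\Db(Y)$, so does $\cF$.

Let $N(Y)$ be the numerical Grothendieck group of $Y$, with the Mukai form $-\chi$. Write $v(E)\in N(Y)$ for the class of an object $E$.

\begin{lem}\label{lem:trace}
Suppose that $[\omega]$ is rational. Then $N(Y)$ embeds isometrically in $N$, with finite index, so that $v(L)=[L]$ for every graded sphere. For all $E\in\Db(Y)$ and $\beta\in H^2(X;\C)$ we have $\phi(\CO(\beta)_E)=\beta\cdot v(E)$.
\end{lem}

\begin{proof}
Since $\Pic Y$ contains two classes with product $1$, line bundles generate $N(Y)$. Hence so do spheres. By (F1), a combination of spheres which vanishes in homology vanishes in $N(Y)$. So a subgroup of $N$ surjects isometrically onto $N(Y)$. Both $N$ and $N(Y)$ have rank $21$, which proves the first claim.

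The trace $\phi(\CO(\beta)_E)$ equals $\phi(\CO(\beta)\cap\mathrm{ch}(E))$. The Chern character $\mathrm{ch}:K_0(Y)\to HH_0(Y)$ of a $K3$ surface factors through $N(Y)$. So both sides of the formula are additive functions of $v(E)$, and they agree on spheres by (F2).
\end{proof}

\subsection{Generic coefficients}\label{sec:generic}

Let $\kappa=[\omega]$ be arbitrary again, and let $M\subset N$ be primitive. An \emph{$M$-sphere} is a graded Lagrangian sphere with class in $M$. Put $H=H_2(X;\Z)/M$. Let $R_\kappa$ be the ring of formal sums $\sum_{a\in H}c_az^a$, with $c_a\in\C$, having finitely many non-zero terms in each set $\{\kappa(a)\le C\}$. It is an integral domain, as one sees by taking leading terms.

Let $\Theta\to X$ be the principal bundle for the torus $H\otimes\R/\Z$ whose Chern class is the projection $H_2(X)\to H$. Choose a section of $\Theta$ over each $M$-sphere, and extend these sections over the Hamiltonian chords which generate the Floer complexes. Each polygon $u$ with boundary on $M$-spheres then has a relative Chern class $a(u)\in H$. By Stokes' theorem and the vanishing of $H^1(S^2)$, the energy of $u$ differs from $\kappa(a(u))$ by a signed sum of constants attached to its corners.

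Counting polygons with weights $z^{a(u)}$ therefore defines an $R_\kappa$-linear $A_\infty$ category $\cF_M$, whose objects are the $M$-spheres. Other choices of sections only rescale the generators. We say that a statement holds \emph{generically} if it holds in $\cF_M$ after extending scalars to the fraction field of $R_\kappa$.

We will often extend scalars further. Two objects with one-dimensional $\End$ are isomorphic exactly when the product $\Hom(E,E')\otimes\Hom(E',E)\to\End(E)$ is non-zero. So a field extension does not affect whether they are isomorphic.

For $\beta\in\Hom(H,\C)\subset H^2(X;\C)$, consider the ring homomorphism
\begin{equation}\label{eq:special}
R_\kappa\longrightarrow\Lambda[[t]],\qquad z^a\longmapsto q^{\kappa(a)}e^{t\beta(a)}.
\end{equation}
It is injective when $\beta$ is, since distinct exponentials are linearly independent. After rescaling generators, the reduction of $\cF_M\otimes\Lambda[[t]]$ modulo $t$ is the full subcategory of $M$-spheres in $\cF$.

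\begin{lem}\label{lem:lift}
The assertions \textup{(F1)} hold generically for $M$-spheres. If two $M$-spheres are isomorphic in $\cF$, then they are generically isomorphic. The converse holds if $M=N$.
\end{lem}

\begin{proof}
Use \eqref{eq:special} with $\beta$ injective. Morphism complexes are finite and free over $\Lambda[[t]]$, so sphericity and Euler characteristics can be checked modulo $t$. Suppose that two twisted complexes have isomorphic spherical reductions. The obstructions to lifting the isomorphism lie in $\Hom^1$ of the reductions, which vanishes. Any lift is an isomorphism by Nakayama's lemma. Apply this to two isomorphic spheres, and to $\tau_LL'$ and the cone of $CF^*(L,L')\otimes L\to L'$.

If $M=N$ then $\kappa$ is injective on $H$, so $z^a\mapsto q^{\kappa(a)}$ already embeds $R_\kappa$ in $\Lambda$.
\end{proof}

Now fix finitely many $M$-spheres in general position, and let $W$ be a regular neighbourhood of their union. The group $H^2(W)$ is the direct sum of the second cohomologies of the spheres. Hence $\Theta$, and every class orthogonal to $M$, is trivial on $W$. We take all Hamiltonian perturbations to be supported in $W$.

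\begin{lem}\label{lem:divisor}
On this finite subcategory, the first-order deformation defined by \eqref{eq:special} has Hochschild class $\CO(\beta)$.
\end{lem}

\begin{proof}
This is the divisor axiom; compare \cite[Section 2.8]{PS} for $\beta=[\omega]$. By linearity assume that $\beta$ is integral, and take all our sections of $\Theta$ to be restrictions of one section over $W$. This trivializes the line bundle associated with $\beta$ over $W$. Extend the trivialization to a generic section. Its zero set is a surface $D$, dual to $\beta$ and disjoint from $W$, with $\beta(a(u))=u\cdot D$.

The derivative of the structure maps at $t=0$ thus counts polygons with an interior marked point on $D$. This is the cochain which defines $\CO(\beta)$, for perturbation data pulled back by forgetting the interior point. Its term of length zero vanishes, because the spheres miss $D$ and bound no non-constant discs.
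\end{proof}

\subsection{Moving to a rational class}

\begin{lem}\label{lem:trick}
Given finitely many $M$-spheres in general position, there is a symplectic form $\omega_1$, with rational class $\kappa_1$ orthogonal to $M$, such that:
\begin{enumerate}
\item $(X,\omega_1)$ is a symplectic $K3$ in which the given spheres are Lagrangian;
\item the $A_\infty$ categories formed by these spheres over $R_\kappa$ (using $\omega$) and over $R_{\kappa_1}$ (using $\omega_1$) both arise by extension of scalars from one category over $R_\kappa\cap R_{\kappa_1}$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose regular perturbation data for $\omega$, with Hamiltonian terms supported in $W$. The compatible complex structures on a tangent space form a symmetric space in which balls are convex. We may therefore keep all the almost complex structures in the data within a fixed distance of one of them. They are then tamed by every form sufficiently $C^0$-close to $\omega$.

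Represent a basis of $M^\perp\subset H^2(X;\R)$ by closed forms vanishing on $W$. Rational points are dense in $M^\perp$, which contains $\kappa$. So there are arbitrarily small linear combinations $\eta$ of these forms for which $\omega_1=\omega+\eta$ has rational class. The spheres are Lagrangian for $\omega_1$, and the Hamiltonian vector fields are unchanged. Hence the same equations, with the same solutions, signs and classes $a(u)$, define both categories. Gromov compactness for the two forms shows that the structure constants lie in both rings.

Finally, take $\eta$ small. By the local Torelli theorem and the stability of K\"ahler forms, $\kappa_1$ contains a form close to $\omega$ which is K\"ahler for a nearby complex structure. Linear interpolation and Moser's theorem identify that form with $\omega_1$.
\end{proof}

\section{Formal deformations of a $K3$ category}\label{sec:def}

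This section is algebraic. Let $Y$ be a projective $K3$ surface over $\Lambda$. As $\Lambda$ is abstractly isomorphic to $\C$, results on complex $K3$ surfaces apply to $Y$. Let $A$ be a finite-dimensional $A_\infty$ model for the endomorphism algebra of a split-generator of $\Db(Y)$. Since $Y$ is smooth and proper, $\Db(Y)$ is the homotopy category of finite-dimensional, cohomologically unital $A$-modules. Let $A_t$ be an uncurved deformation of $A$ over $\Lambda[[t]]$.

\subsection{Families and the generic fibre}

A \emph{family} $\cE$ is an $A_\infty$ module over $A_t\otimes\Lambda[[s]]$, where $s=t^{1/d}$ for some $d\ge1$, which is finite and free over $\Lambda[[s]]$ and has cohomologically unital reduction $\cE_0=\cE/s\cE$. We regard $\cE_0$ as an object of $\Db(Y)$, and we increase $d$ whenever convenient.

The complex $\hom(\cE,\cG)$ is $\hom(\cE_0,\cG_0)[[s]]$ with a deformed differential. By homological perturbation it is homotopy equivalent to a finite free complex
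\begin{equation}\label{eq:model}
\Hom^*(\cE_0,\cG_0)\otimes\Lambda[[s]].
\end{equation}

Let $\K=\bigcup_d\Lambda((t^{1/d}))$, an algebraically closed field. Let $\cT$ be the category whose objects are families, with morphism spaces $H^0\hom(\cE,\cG)\otimes\K$. Each morphism is a scalar multiple of a morphism of families, and so has a cone. Thus $\cT$ is the homotopy category of a pretriangulated dg category. From \eqref{eq:model} we get
\begin{equation}\label{eq:semi}
\dim\Hom^i_\cT(\cE,\cG)\le\dim\Hom^i(\cE_0,\cG_0),\qquad \chi(\cE,\cG)=\chi(\cE_0,\cG_0).
\end{equation}
The Yoneda functor embeds twisted complexes over $A_t\otimes\K$ fully faithfully in $\cT$, since the Yoneda map is a quasi-isomorphism modulo $t$.

\begin{lem}\label{lem:serre}
On any finite set of objects of $\cT$ there are natural isomorphisms $\Hom^i(\cE,\cG)^\vee\cong\Hom^{2-i}(\cG,\cE)$.
\end{lem}

\begin{proof}
Add the free module to the set. Using \eqref{eq:model}, let $B$ be a finite free $A_\infty$ model over $\Lambda[[s]]$ for the endomorphism algebra of the direct sum. Its reduction is the endomorphism algebra of a split-generator of $\Db(Y)$. As $Y$ has trivial canonical bundle, the bimodules $B$ and $B^\vee[-2]$ have quasi-isomorphic reductions. The obstructions to lifting this quasi-isomorphism, order by order in $s$, lie in
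\[
HH^1(Y)=H^1(\cO_Y)\oplus H^0(T_Y)=0.
\]
So $B\simeq B^\vee[-2]$. Now tensor with $\K$ and take cohomology.
\end{proof}

\subsection{Semistable reduction}

We recall what we need from \cite[Theorem 1.1 and Section 8]{Br08}. Suppose that $x,y\in N(Y)_\R$ span a positive two-plane orthogonal to no root. After possibly changing the sign of $x$, there is a stability condition $(Z,\cP)$ on $\Db(Y)$ with $Z(E)=(x+iy)\cdot v(E)$. For each $C$, only finitely many classes of stable objects have $|Z|\le C$.

Fix such a stability condition. The \emph{mass} $m(E)$ is the sum of $|Z|$ over the Harder--Narasimhan factors of $E$, and $\varphi^\pm(E)$ are their largest and smallest phases. The mass takes finitely many values below any given bound, so we can argue by induction on it.

\begin{lem}\label{lem:mass}
Let $P,Q$ be non-zero, with $\varphi^-(P)>\varphi^+(Q)$. If $Q\to E'\to P\xrightarrow{c}Q[1]$ is an exact triangle with $c\ne0$, then $m(E')<m(P)+m(Q)$.
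\end{lem}

\begin{proof}
Let $H^*_\theta$ denote cohomology with respect to the heart $\cP(\theta,\theta+1]$. On this heart the additive function $\Imag(e^{-i\pi\theta}Z)$ is non-negative. If $E$ has Harder--Narasimhan factors $E_j$ of phases $\varphi_j$, put
\[
\ell_\theta(E)=\sum_k\Imag\big(e^{-i\pi\theta}Z(H^k_\theta E)\big)=\sum_j|Z(E_j)|\,|\sin\pi(\varphi_j-\theta)|.
\]
Then $\ell_\theta$ has period one in $\theta$, and $m=\frac\pi2\int_0^1\ell_\theta\,d\theta$. The long exact sequence gives
\[
\ell_\theta(E')=\ell_\theta(P)+\ell_\theta(Q)-2\sum_k\ell_\theta\big(\operatorname{im}H^k_\theta(c)\big).
\]
Suppose that $\varphi^+(Q)<\theta<\varphi^-(P)$. Then $P$ lies in degrees $\le0$ and $Q[1]$ in degrees $\ge0$, so $H^0_\theta(c)\neq0$. Its image is a subobject of $H^0_\theta(Q[1])$, so has phases in the open interval $(\theta,\theta+1)$. The correction term is therefore positive for these $\theta$, and it is non-negative for all $\theta$.
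\end{proof}

\begin{lem}\label{lem:langton}
Let $\cE$ be a family and $P\to\cE_0\to Q$ an exact triangle. Then one of the following holds.
\begin{enumerate}
\item There is an exact triangle of families $\cE'\to\cE\to\cE''$ with $\cE'_0\cong P$ and $\cE''_0\cong Q$.
\item $\cE$ is isomorphic in $\cT$ to a family $\cE'$ for which there is an exact triangle $Q\to\cE'_0\to P\xrightarrow{c}Q[1]$ with $c\neq0$.
\end{enumerate}
\end{lem}

\begin{proof}
Deformations transfer along homotopy equivalences. So we may assume that $\cE_0=P\oplus Q$ as a graded vector space, with $P$ a submodule. View the module structure of $\cE$ as a differential on its bar comodule. In block form it is
\[
D=\begin{pmatrix}D_P&e\\ s^jc&D_Q\end{pmatrix},\qquad j\ge1.
\]
The lower left entry of $D^2=0$ shows that the reduction $c_0$ of $c$ is a cocycle in $\hom^1(P,Q)$.

If $[c_0]\ne0$, conjugate by $\operatorname{diag}(1,s^{-j})$. The result
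\[
\begin{pmatrix}D_P&s^je\\ c&D_Q\end{pmatrix}
\]
defines a family as in (2).

If $c_0$ is the coboundary of $h$, conjugate by $\left(\begin{smallmatrix}1&0\\ \pm s^jh&1\end{smallmatrix}\right)$. For the appropriate sign this increases $j$, and it does not change $\cE_0$. Now repeat. If the first case never occurs, the product of these conjugations converges $s$-adically and makes $D$ upper triangular. This gives (1).
\end{proof}

\subsection{A finite length heart}

\begin{prop}\label{prop:heart}
Let $M\subset N(Y)$ be a subgroup whose orthogonal complement in $N(Y)_\R$ contains a positive vector. Suppose that $v(\cE_0)\in M$ for every family $\cE$. Then $\cT$ has a bounded t-structure whose heart $\cH$ has finite length. The formula $v(\cE)=v(\cE_0)$ defines a homomorphism $K_0(\cT)\to M$, which sends the non-zero objects of $\cH$ into an open half-space.
\end{prop}

\begin{proof}
Take $y$ positive and orthogonal to $M$, and take $x\in y^\perp$ positive and very general. Use the corresponding stability condition. A semistable object with class in $M$ has real central charge, and hence integer phase. Let $\cH\subset\cT$ consist of the objects isomorphic to a family $\cG$ with $\cG_0\in\cP(0)$.

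We claim that every family $\cE$ has a finite filtration in $\cT$ with factors $\cG^k[k]$, in order of decreasing $k$, such that
\[
\cG^k_0\in\cP(0),\qquad \varphi^-(\cE_0)\le k\le\varphi^+(\cE_0),\qquad v(\cE_0)=\sum_k(-1)^kv(\cG^k_0).
\]
We argue by induction on $m(\cE_0)$. If $\cE_0=0$ then $\cE=0$ by \eqref{eq:semi}. If $\cE_0$ is semistable then its phase is an integer, and there is nothing to prove.

Otherwise, cut the Harder--Narasimhan filtration into two non-zero parts $P\to\cE_0\to Q$, and apply Lemma \ref{lem:langton}. In case (1), the claim holds for $\cE'$ and $\cE''$ by induction. Their filtrations fit together because $\varphi^-(P)>\varphi^+(Q)$. In case (2), $\cE'_0$ has the same class as $\cE_0$, its phases lie in $[\varphi^-(\cE_0),\varphi^+(\cE_0)]$, and it has smaller mass by Lemma \ref{lem:mass}. This proves the claim.

By \eqref{eq:semi}, there are no morphisms of negative degree between objects of $\cH$. Together with the claim, this shows that $\cH$ is the heart of a bounded t-structure \cite[Lemma 3.2]{Br07}.

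Suppose that $0\ne\cG_0\in\cP(0)$. The complex \eqref{eq:model} for $\hom(\cG,\cG)$ lies in degrees $\geq0$, so its $H^0$ is torsion-free. The identity of $\cG$ therefore survives in $\cT$, that is, $\cG\ne0$. The claim now shows that $v(\cE_0)=0$ whenever $\cE=0$ in $\cT$. Applying this to cones, we see that $v(\cE_0)$ depends only on the isomorphism class of $\cE$ in $\cT$. It is clearly additive on triangles.

Finally, $Z\circ v$ is an additive function on $\cH$ which is bounded below by a positive constant on non-zero objects. This gives both the finite length and the half-space.
\end{proof}

\section{Spherical objects in the generic fibre}\label{sec:sph}

We keep the hypotheses of Proposition \ref{prop:heart}, and assume in addition that $M$ is contained in an admissible group. Our aim is the following.

\begin{defn}
Spherical objects $E_1,\dots,E_m$ form a \emph{simple collection} if $\Hom^k(E_i,E_j)=0$ for all $k\le0$ and $i\ne j$.
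\end{defn}

\begin{prop}\label{prop:classify}
Let $L_1,\dots,L_r$ be a simple collection in $\cT$ whose classes span all the roots of $M$, and let $E_1,\dots,E_m$ be any simple collection. Then there are a word $g$ in the functors $T_{L_i}^{\pm1}$, an integer $k$ and an injection $\pi$ such that $E_j\cong gL_{\pi(j)}[k]$ for all $j$.
\end{prop}

\subsection{Rigid objects}

Call $E$ \emph{rigid} if $\Hom^1(E,E)=0$. The next statement is Mukai's lemma; compare \cite{HMS08,BB}.

\begin{lem}\label{lem:mukai}
If $P\to E\to Q$ is an exact triangle in $\cT$ with $E$ rigid and $\Hom(P,Q)=0$, then $P$ and $Q$ are rigid.
\end{lem}

\begin{proof}
Filter $\hom(E,E)$ with graded pieces $\hom(Q,P)$, $\hom(P,P)\oplus\hom(Q,Q)$ and $\hom(P,Q)$. In the resulting spectral sequence, $\Hom^1(P,P)\oplus\Hom^1(Q,Q)$ can only receive a differential from $\Hom^0(P,Q)$, and can only emit one to $\Hom^2(Q,P)$. Both groups vanish, the second by Lemma \ref{lem:serre}.
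\end{proof}

Consider the simple objects of $\cH$ which are spherical. The classes of two non-isomorphic ones have product $\dim\Hom^1\geq0$. By Lemma \ref{lem:linear} there are finitely many, say $S_1,\dots,S_p$, and their classes are independent. Either these classes span a negative definite lattice, or $p=2$ and $v(S_1)\cdot v(S_2)\ge2$. Let $\cC\subset\cT$ be the triangulated subcategory which the $S_i$ generate. Their extension closure $\cH_\cC$ is the heart of a bounded t-structure on $\cC$.

\begin{lem}\label{lem:rigid}
Every rigid object of $\cT$ lies in $\cC$.
\end{lem}

\begin{proof}
Applying Lemma \ref{lem:mukai} to truncations, we reduce to a non-zero rigid object $E\in\cH$. Let $S$ be a simple subobject of $E$, and let $P\subset E$ be the largest subobject all of whose composition factors are $S$. Then $\Hom(P,E/P)=0$, so $P$ and $E/P$ are rigid. Hence $\chi(P,P)=2\dim\End(P)>0$, and so $\chi(S,S)>0$. But $\chi(S,S)=2-\dim\Hom^1(S,S)$ is even, so $S$ is spherical. We conclude by induction on the length of $E$.
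\end{proof}

\subsection{Tilting}

A \emph{standard heart} in $\cC$ is one of the form $g\cH_\cC[k]$, where $g$ lies in the group generated by the $T_{S_i}$. The twists in the simple objects of any standard heart generate this same group.

Recall that a torsion pair $(\cU,\cV)$ in a heart $\cA$ defines a \emph{tilt} $\cA'=\langle\cV[1],\cU\rangle$, in which $(\cV[1],\cU)$ is a torsion pair. The tilts of $\cA$ are exactly the bounded hearts contained in the extension closure $\langle\cA[1],\cA\rangle$.

Let $S$ be a simple object of a standard heart $\cA$. The \emph{simple tilt at $S$} is the one for which $\cV$ consists of the sums of copies of $S$, and $\cU=\{E:\Hom(E,S)=0\}$. It equals $T_S^{-1}\cA$, and so is standard. Indeed, $T_S^{-1}S=S[1]$. For any other simple object $S'$, the object $T_S^{-1}S'$ is an extension of $S'$ by copies of $S$, and $\Hom(T_S^{-1}S',S)=\Hom(S',S[-1])=0$. So $T_S^{-1}\cA$ is contained in the tilt, and nested bounded hearts are equal.

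\begin{lem}\label{lem:tilt}
The members of a simple collection are simple objects of a single standard heart.
\end{lem}

\begin{proof}
Put $E=\bigoplus E_i$, which lies in $\cC$ by Lemma \ref{lem:rigid}. Choose a standard heart $\cA$ for which $E$ has cohomology in degrees $[-w,0]$, with $w$ as small as possible.

Call a tilt $\cA'=\langle\cV[1],\cU\rangle$ of $\cA$ \emph{permitted} if it is standard and $H^0_\cA(E)\in\cU$. In that case $E$ again has $\cA'$-cohomology in degrees $[-w,0]$. Moreover $H^{-w}_{\cA'}(E)$ is the torsion part of $H^{-w}_\cA(E)$, so it lies in $\cU$. It is non-zero by the minimality of $w$. Call a permitted tilt \emph{terminal} if $\Hom(E,S)\neq0$ for each simple object $S$ of $\cA'$ which lies in $\cU$.

\smallskip
\emph{Step 1: a terminal tilt has the required property.} Let $S$ be any simple subobject of $H^{-w}_{\cA'}(E)$ in $\cA'$. Since $\cU$ is closed under subobjects in $\cA'$, we have $S\in\cU$. So there is a composition
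\[
E\to H^0_{\cA'}(E)\twoheadrightarrow S\hookrightarrow H^{-w}_{\cA'}(E)\to E[-w]
\]
which is non-zero on $H^0_{\cA'}$. As $E$ has no endomorphisms of negative degree, $w=0$. Then $S$ is the image of an element of $\End(E)=\K^m$, so it is one of the $E_i$. Taking $S\subset E_j$ gives $\Hom(E_i,E_j)\ne0$. Hence $i=j$, and $E_j$ is simple.

\smallskip
\emph{Step 2: a terminal tilt exists if the $v(S_i)$ span a negative definite lattice.} Begin with $\cA'=\cA$. If $\cA'$ is not terminal, take a simple object $S\in\cU$ with $\Hom(E,S)=0$, and pass to the simple tilt at $S$. The new heart lies in $\langle\cA[1],\cA\rangle$, is permitted, and contains both $\cV[1]$ and $S[1]$. So all later hearts contain $S[1]$, and none of them contains an object of class $v(S)$. The successive objects $S$ therefore have distinct classes. These classes are roots in a definite lattice, so the process stops.

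\smallskip
\emph{Step 3: a terminal tilt exists if $p=2$ and $n=v(S_1)\cdot v(S_2)\ge2$.} If $\cA$ is not terminal, name its simple objects $S,S'$ so that $\Hom(E,S)=0$. Choose a stability condition on $\cC$, with heart $\cA$ and slicing $\cQ$, for which $S$ has smaller phase than $S'$.

Put $P_0=S$ and $P_{-1}=S'[-1]$. We extend these to a sequence of stable objects $P_j$, for $j\in\Z$, with increasing phases $\varphi_j$, such that
\[
\cA_j=\cQ[\varphi_j,\varphi_j+1)\quad\text{is standard, with simple objects $P_j$ and $P_{j-1}[1]$.}
\]
This holds for $j=0$. Suppose that it holds for $j$. All semistable objects of $\cA_j$ have phases in $[\varphi_j,\varphi_{j-1}+1]$, and those of either extreme phase are sums of copies of one simple object. Hence $\cQ(\varphi_j,\varphi_j+1]$ is the simple tilt $T_{P_j}^{-1}\cA_j$. Its simple objects are $P_j[1]$ and $P_{j+1}:=T_{P_j}^{-1}P_{j-1}[1]$, so it equals $\cA_{j+1}$. Dually, $\cA_{j-1}=T_{P_{j-1}}\cA_j$. The construction also shows that no semistable object has phase strictly between $\varphi_{j-1}$ and $\varphi_j$.

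Since $v(P_{j-1})\cdot v(P_j)=-n<0$, the classes $v(P_j)$ all lie on one branch of the conic $\{v^2=-2\}$. They are distinct lattice points, arranged in order along this branch, so they go to infinity in both directions. Their rays therefore converge to the two boundary rays of one component of $\{v^2<0\}$. The other component is the negative of this one. It follows that every semistable object with $v^2<0$ is a shift of a sum of copies of some $P_j$.

The Harder--Narasimhan factors of each $E_i$ are rigid by Lemma \ref{lem:mukai}, and so have $v^2<0$. Hence $E$ has a non-zero map to an object $P_j[e]\in\cA$ whose phase is the smallest phase of $E$. The heart $\cA_j[e]$ is then a permitted tilt of $\cA$. As $\Hom(E,S)=0$, we have $\varphi_j+e>\varphi_0$, and therefore $\varphi_{j-1}+e\ge\varphi_0$. So the other simple object $P_{j-1}[e+1]$ of this tilt lies in $\cA[1]$, and not in $\cU$. The tilt is terminal.
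\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:classify}]
By Lemma \ref{lem:tilt}, the $L_i$ are simple in a standard heart $\cA$. The classes of the $p$ simple objects of $\cA$ are independent roots of $M$, so $p\le r$. Thus the $L_i$ are all the simple objects of $\cA$. Every standard heart is consequently of the form $g\cA[k]$, with $g$ a word in the $T_{L_i}^{\pm1}$. Now apply Lemma \ref{lem:tilt} to the $E_j$.
\end{proof}

\section{Symplectic consequences}

Throughout this section, $(X,\omega)$ is a symplectic $K3$, the subgroup $M\subset N$ is admissible, and $L_1,\dots,L_r$ is a basic configuration for $M$. Let $F_r$ be the free group on $r$ generators, mapped to $G(X,\omega)$ by the Dehn twists $\tau_{L_i}$.

\subsection{Lagrangian spheres}

\begin{thm}\label{thm:generic}
Let $E_1,\dots,E_m$ be $M$-spheres which generically form a simple collection. There are $g\in F_r$, an integer $k$ and an injection $\pi$ such that each $E_j$ is generically isomorphic to $gL_{\pi(j)}[k]$.
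\end{thm}

\begin{proof}
\emph{Step 1: reduction to a rational class.} Put the $L_i$ and $E_j$ in general position by Hamiltonian isotopies. By Lemma \ref{lem:lift} we may replace Dehn twists by twist functors. The hypothesis and conclusion then concern only twisted complexes built from these finitely many spheres, and are unaffected by field extension. So, by Lemma \ref{lem:trick}, we may assume that $[\omega]$ is rational. The $L_i$ still form a simple collection generically, and their classes still span the roots of $M$. Let $Y$ be the mirror given by Theorem \ref{thm:HK}.

\smallskip
\emph{Step 2: $M$-spheres split-generate $\Db(Y)$.} Let $\cO(1)$ be very ample. The bundles $\cO(-l)$, $\cO(-l-1)$ and $\cO(-l-2)$ split-generate \cite{Orlov}. Let $V$ be the sphere mirror to any one of them. For $l$ large we have $HF^*(V,L_1)\ne0$, by Serre's theorems.

The sphere $\tau_V^2L_1$ has the same class as $L_1$, so it is an $M$-sphere. It is not isomorphic to $L_1$, because $HF^*(V,\tau_V^2L_1)$ is a non-trivial shift of $HF^*(V,L_1)$. Hence the cone of $L_1\to T_V^2L_1$ is a non-zero object of the triangulated category generated by $V$.

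That category is the derived category of finite-dimensional dg modules over $\Lambda[\xi]$, with $|\xi|=-1$ and with $V$ corresponding to $\Lambda$ \cite{KYZ}. Its objects are sums of shifts of the modules $\Lambda[\xi]/\xi^e$, and the cone of $\xi$ on such a module has $\Lambda$ as a summand. So $L_1$ and $\tau_V^2L_1$ split-generate $V$.

Add the three spheres $\tau_V^2L_1$ to the $L_i$ and $E_j$, and let $A$ be the endomorphism algebra of the direct sum in $\cF$. Choose an injective homomorphism $\beta:H\to\C$, and let $A_t$ be the deformation defined by \eqref{eq:special}. We are now in the setting of Section \ref{sec:def}.

\smallskip
\emph{Step 3: every family has class in $M$.} First let $\cE$ be a family over $\Lambda[[t]]$. The obstruction to extending $\cE_0$ to first order is the image of the deformation class in $\Hom^2(\cE_0,\cE_0)$. So $\CO(\beta)_{\cE_0}=0$ by Lemma \ref{lem:divisor}. Lemma \ref{lem:trace} gives $\beta\cdot v(\cE_0)=0$, which means that $v(\cE_0)\in M$.

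A family over $\Lambda[[t^{1/d}]]$ can be regarded as a family over $\Lambda[[t]]$. Its reduction modulo $t$ has class $d\,v(\cE_0)$. Since $M$ is primitive, we again get $v(\cE_0)\in M$.

\smallskip
\emph{Step 4: conclusion.} By Lemma \ref{lem:linear}(1) and Step 3, Propositions \ref{prop:heart} and \ref{prop:classify} apply to $M\cap N(Y)$. They give the required isomorphisms in $\cT$, and hence between twisted complexes over $A_t\otimes\K$. Since \eqref{eq:special} embeds $R_\kappa$ in $\K$, the objects are generically isomorphic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:spheres}]
If $\Delta(X,\omega)$ is empty, there are no Lagrangian spheres. Otherwise $N$ is admissible, by definition or by Lemma \ref{lem:exist}. Apply Theorem \ref{thm:generic} with $M=N$ and $m=1$, followed by Lemma \ref{lem:lift}.
\end{proof}

\subsection{The action on spheres}

Let $\cS_M$ be the set of $M$-spheres modulo generic isomorphism and shift. Let $G_M\subset G(X,\omega)$ be the subgroup which preserves $M$ and acts trivially on $H=H_2(X)/M$. It contains $I(X,\omega)$ and the twists $\tau_{L_i}$. Its elements preserve the bundle $\Theta$ up to isomorphism. Symplectic isotopies of $X$ are Hamiltonian, so $G_M$ acts on $\cS_M$.

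\begin{lem}\label{lem:determined}
An element $f\in G_M$ which fixes each $L_i$ in $\cS_M$ acts trivially on $\cS_M$.
\end{lem}

\begin{proof}
If $f$ fixes $E$, then in $\cS_M$ we have
\[
f\tau_{L_i}^{\pm1}E=T_{fL_i}^{\pm1}(fE)=T_{L_i}^{\pm1}E=\tau_{L_i}^{\pm1}E.
\]
So $f$ fixes the $F_r$-orbits of the $L_i$ pointwise. These orbits cover $\cS_M$, by Theorem \ref{thm:generic} with $m=1$.
\end{proof}

\begin{lem}\label{lem:free}
If $\Delta(M)$ is infinite, then $F_2$ acts faithfully on $\cS_M$.
\end{lem}

\begin{proof}
We adapt the argument of \cite{Keating}, working with generic coefficients. Write $T_i=T_{L_i}$ and $h_i(E)=\dim\Hom^*(L_i,E)$, so that $h_i(T_iE)=h_i(E)$. Recall that $\Hom^*(L_2,L_1)$ has dimension $n\ge2$ and lies in degree one. We claim that
\begin{equation}\label{eq:ping}
h_2(E)+h_2(T_1^kE)\ge2h_1(E)\qquad\text{for all }k\ne0.
\end{equation}
Replacing $E$ by $T_1^kE$ if necessary, assume that $k>0$. The cone $C$ of the natural map $E\to T_1^kE$ lies in the category generated by $L_1$. That category has a bounded t-structure whose heart consists of the sums of copies of $L_1$. Let $\ell$ be the total number of copies in the cohomology of $C$. The spectral sequence for $\Hom^*(L_1,C)$ gives $h_1(C)\le2\ell$. The one for $\Hom^*(L_2,C)$ has a single row, so $h_2(C)=n\ell$.

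The map $\Hom^*(L_1,E)\to\Hom^*(L_1,T_1E)$ vanishes by the definition of $T_1$. Hence $h_1(C)=2h_1(E)$, and $\ell\ge h_1(E)$. As $h_2(E)+h_2(T_1^kE)\ge h_2(C)$, this proves \eqref{eq:ping}.

Let $\mathcal X_1=\{h_2>h_1\}$ and $\mathcal X_2=\{h_1>h_2\}$, which are disjoint subsets of $\cS_M$. They are non-empty: the triangle $L_1^{\oplus n}[-1]\to L_2\to T_1L_2$ gives $h_2(T_1L_2)\ge n^2>n=h_1(T_1L_2)$, and symmetrically. By \eqref{eq:ping}, $T_1^k\mathcal X_2\subset\mathcal X_1$ for $k\ne0$. Likewise $T_2^k\mathcal X_1\subset\mathcal X_2$. The ping-pong lemma completes the proof.
\end{proof}

\subsection{Symplectic Torelli groups}

Let $\Pi\subset F_r$ be the kernel of the action on $H^2(X;\Z)$. It maps to $I(X,\omega)$, and $F_r/\Pi$ is the group generated by the reflections in the $\delta_i$.

Given $f\in I(X,\omega)$, choose a graded lift of $f$. The spheres $fL_i$ meet only in degree one, so they form a simple collection. Theorem \ref{thm:generic} provides $g\in F_r$, an integer $k$ and a permutation $\pi$ such that, generically,
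\begin{equation}\label{eq:fg}
fL_i\cong gL_{\pi(i)}[k]\qquad\text{for all }i.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:exist} we may take $M$ of rank two with $\Delta(M)$ infinite. Then $r=2$ and $F_2/\Pi=\Z/2*\Z/2$. So $\Pi$ is the normal closure of the squares of the two generators. It is a non-trivial normal subgroup of infinite index in a free group, and hence $\Pi\cong F_\infty$. Its image in $G(X,\omega)$ is generated by squared Dehn twists, which lie in $K(X,\omega)$ \cite{SeidelLect}.

Let $f\in I(X,\omega)$, and take homology classes in \eqref{eq:fg}. We obtain $g\delta_{\pi(i)}=\pm\delta_i$, with a sign independent of $i$. Each non-trivial element of the infinite dihedral group sends exactly one of $\delta_1,\delta_2$ to a negative root. Therefore $g\in\Pi$ and $\pi=\mathrm{id}$. By Lemma \ref{lem:determined}, $f$ and $g$ induce the same permutation of $\cS_M$.

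It follows that $I(X,\omega)$ and $\Pi$ have the same image in the permutation group of $\cS_M$. By Lemma \ref{lem:free}, $\Pi$ maps isomorphically onto this image. The action on $\cS_M$ is therefore a homomorphism $I(X,\omega)\to\Pi$ which is left inverse to $\Pi\to I(X,\omega)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
(1) By Lemma \ref{lem:lift}, an element which fixes every Fukaya-isomorphism class of spheres acts trivially on $\cS_M$. So the retraction just constructed factors through $\bar I(X,\omega)$. If $N$ has rank two then $M=N$, and $\cS_M$ is the set of Fukaya-isomorphism classes itself. In that case $\bar I(X,\omega)\cong\Pi$.

(2) We may assume that $\Delta(X,\omega)$ is non-empty. Take $M=N$, using Lemma \ref{lem:exist}, and let a bar denote the image of a group among the permutations of $\cS_N$. Let $\Sigma\subset\bar G_N$ consist of the elements which permute the $L_i$. It is finite by Lemma \ref{lem:determined}, and \eqref{eq:fg} shows that $\bar I(X,\omega)\subset\bar F_r\Sigma$. The reflection group $F_r/\Pi$ is now finite. So $\Pi$ is finitely generated, and $\bar I(X,\omega)$ is covered by finitely many cosets of its subgroup $\bar\Pi$. Hence $\bar I(X,\omega)$ is finitely generated.
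\end{proof}

\end{document}
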